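# SCROLLAR INVARIANTS AND PLANE CONFIGURATIONS

Claude

*Autonomous unpublished manuscript*

In 1946 A. Maroni divided the trigonal curves of a given genus into classes, according to the rational scroll which contains the canonical model [Ma]. His invariant extends to coverings $f:C\to\mathbf P^1$ of any degree $m$ [S, CE]. For a smooth connected curve $C$ we have
$$f_*\mathcal O_C=\mathcal O\oplus\mathcal O(-e_1)\oplus\dots\oplus\mathcal O(-e_{m-1}),$$
and the positive integers $e_i$ are called the scrollar invariants of $f$. The question of which collections of integers arise in this way is known as the Tschirnhausen realization problem.

The answer is classical for $m=3$. It was found for $m=4$ by R. Vakil and S. Vemulapalli [VV], and the degrees 5 and 6 were treated by S. Frengley and S. Vemulapalli [FV1, FV2]. In arbitrary degree, a general covering has balanced invariants [B], and every collection occurs after a large constant is added to its terms [DP]. On the other hand, the multiplication in $f_*\mathcal O_C$ imposes inequalities on the $e_i$ [O, VV]. All these conditions are numerical, and one might hope for a general answer of the same kind.

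We show that the general problem is as hard as solving arbitrary polynomial equations. To every affine scheme $Y$ of finite type over $\mathbb Z$ we attach, in polynomial time, a collection $(e_i)$ such that the space of *all* coverings with these invariants maps smoothly onto $Y$, with irreducible fibres (see theorem 1 in section 4). Hence the answer depends on the characteristic, the problem is NP-hard, and the Maroni strata have arbitrary singularities. The same equations govern all multiples $(ne_i)$, so the difficulty persists in large genus (theorem 2).

The closest earlier result is Vakil's Murphy's law for curves with a linear system [V]. From it we take the idea of transporting Mnëv's configurations [Mn] by branched coverings. That theorem describes a neighbourhood of a chosen point of a moduli space, whereas for an existence problem we must control every point. For this we use large gaps between the invariants to force intermediate coverings. In the setting of Weierstrass semigroups this device goes back to K.-O. Stöhr and F. Torres [T].

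Section 1 contains some lemmas on the graded ring of a covering. In section 2 we use spectral curves [BNR] to turn conditions on line bundles into conditions on the structure sheaf of a larger covering. In section 3 we express collinearity of points by conditions on line bundles, and section 4 contains the main results. In the appendix we prove the form of Mnëv's theorem which we need. Everything is done over $\mathbb Z$.

## 1. Coverings and graded modules

A *covering* over a scheme $T$ is a smooth projective curve $C\to T$ with geometrically connected fibres, together with a finite map $f:C\to\mathbf P^1_T$ which is separable on every fibre. We write $\mathcal V(n)=\mathcal V\otimes f^*\mathcal O(n)$.

**Definition 1.** A *type* is a nonzero polynomial $\rho=\sum_i t^{e_i}$, with $e_i\ge0$ and repetitions allowed. A coherent sheaf $\mathcal V$ on $C$ *has type* $\rho$ if $f_*\mathcal V\cong\bigoplus_i\mathcal O(-e_i)$ locally on $T$. The type of the covering is the type of $\mathcal O_C$.

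For a vector bundle over $T=\operatorname{Spec}\Lambda$, an equivalent condition is that the type is correct on the fibres and all modules $H^1(C,\mathcal V(n))$ are locally free. Indeed, $H^0$ then commutes with base change, so a splitting on a fibre extends to a neighbourhood. Thus the type defines a locally closed subscheme of $T$ by means of Fitting ideals. Also, a direct summand of a bundle of constant type has locally constant type.

The coverings of type $\rho$ form an algebraic stack $\mathcal H(\rho)$ of finite type over $\mathbb Z$, the *Maroni stratum*.

Put $S=\Lambda[x_0,x_1]$. We attach to $C$ and $\mathcal V$ the graded ring and module
$$A=\bigoplus_n H^0(C,\mathcal O(n)),\qquad V=\bigoplus_n H^0(C,\mathcal V(n)).$$
After shrinking $T$ they are free over $S$, and the types list the degrees of their generators. Conversely, $C=\operatorname{Proj}A$. A graded $A$-module which is $S$-free of the same rank as $A$ defines a line bundle, since its sheaf is flat over $T$ and torsion free of rank one on the fibres.

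Let the covering have type $\rho_0$ and let a line bundle $L$ have type $\rho$. The degree $m$ of $f$, the genus $g$ and the degree of $L$ are given by
$$m=\rho_0(1)=\rho(1),\qquad g=\rho_0'(1)-m+1,\qquad \deg L=\rho_0'(1)-\rho'(1).\tag{1}$$
Below, $c$ denotes a positive integer.

**Lemma 1.**

*i) A line bundle of type $\rho_0$ is trivial locally on $T$.*

*ii) Suppose the types of $\mathcal O_C$ and of line bundles $L,M$ have degrees at most $c$. For $n\ge4c$ the bundle $L\otimes M^{-1}(n)$ has degree at least $2g+1$. In particular, on each fibre it has no $H^1$ and its sections generate all 1-jets.*

PROOF. In i) the bundle has degree zero. The generator of degree zero of its module is nonzero on every fibre, so it vanishes nowhere. In ii), formulas (1) give $g\le mc$ and $|\deg L-\deg M|\le mc$. The degree in question is therefore at least $3mc\ge2g+1$. ∎

**Lemma 2.** *Let a covering $\tilde C$ have type $\rho_0+t^w\sigma$, where $\rho_0,\sigma$ are types, $\deg\rho_0\le c$ and $w>2c$. Then it factors canonically through a covering $C$ of type $\rho_0$.*

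PROOF. Let $\tilde A$ be the ring of $\tilde C$, and let $A$ be the $S$-submodule generated by the elements of degree at most $c$. It is spanned by part of a basis of $\tilde A$, and its formation commutes with base change. It contains all elements of degree at most $2c$, so it is a subring.

Over an algebraically closed field $\tilde A$ is a normal domain. Since $\tilde A/A$ has no $S$-torsion, we have $A=\tilde A\cap\operatorname{Frac}A$. Hence $A$ is normal too, and the flat family $C=\operatorname{Proj}A$ has smooth connected geometric fibres. Separability is inherited from $\tilde C$. ∎

**Lemma 3.** *Let $\rho_0,\dots,\rho_k$ be types of degree at most $c$, with the same value at $1$. Let $C$ have type $\rho_0$, and let a sheaf $\mathcal V$ on $C$ have type*
$$\sum_{j=1}^k t^{w_j}\rho_j,\qquad w_{j+1}-w_j\ge4c.$$
*Then $\mathcal V$ has a canonical increasing filtration with quotients $L_j(-w_j)$, where $L_j$ is a line bundle of type $\rho_j$. The filtration splits if $T$ is affine.*

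PROOF. After a twist we may assume $w_1=0$. The $S$-submodule of $V$ generated in degrees at most $c$ contains all elements of degree at most $2c$, so it is an $A$-submodule. It is $S$-free of type $\rho_1$ and has a free quotient. This gives $L_1$, and we continue with the quotient.

For $i<j$, the extensions of $L_j(-w_j)$ by $L_i(-w_i)$ are classified by $H^1(L_i\otimes L_j^{-1}(w_j-w_i))$. This group vanishes by lemma 1. ∎

**Lemma 4.** *Let $A\subset B$ be the rings of two coverings over a local ring $\Lambda$. Suppose that $B$ has an $A$-basis $y_0,\dots,y_{k-1}$ with $\deg y_i=iu$, where $u>0$ and $k$ is prime. Then $1,y_1,\dots,y_1^{k-1}$ is also a basis.*

PROOF. By degree, the matrix expressing these powers in the given basis is triangular, with diagonal entries in $\Lambda$. On the closed fibre $y_1\notin\operatorname{Frac}A$, and the extension of fraction fields has prime degree $k$. So the powers are linearly independent there, and the diagonal entries are units. ∎

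**Definition 2.** A morphism of algebraic stacks of finite type over $\mathbb Z$ is *good* if it is smooth, its fibres are nonempty and geometrically irreducible, and every point of the target with values in an infinite field lifts to the source.

Good morphisms are stable under composition and base change. An open subset of an affine space bundle which meets every fibre is good over the base.

**Lemma 5.** *Suppose that a composition $\mathcal U\to\mathcal X\to\mathcal Y$ is good, and that every point of $\mathcal X$ with values in a local ring lifts to $\mathcal U$. Then $\mathcal X\to\mathcal Y$ is good.*

PROOF. To solve an infinitesimal lifting problem for $\mathcal X\to\mathcal Y$, lift the given point to $\mathcal U$, solve the problem there and project back. This proves smoothness. The remaining properties hold because the fibres of $\mathcal U$ map onto those of $\mathcal X$. ∎

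## 2. Elimination of line bundles

Let $\mathcal V$ be a bundle of rank $k\ge2$ on a curve $C$, and let $N$ be a line bundle. A map $\Phi:\mathcal V\to\mathcal V\otimes N$ defines the *spectral curve* $\det(y-\Phi)=0$ in the total space of $N$. The direct image of its structure sheaf is $\bigoplus_{i=0}^{k-1}N^{-i}$. The bundle $\mathcal V$ is the direct image of a sheaf on the spectral curve, on which $y$ acts by $\Phi$ [BNR].

**Lemma 6.** *Let $C$ be a smooth projective curve over an algebraically closed field. Suppose the sections of $\operatorname{End}(\mathcal V)\otimes N$ generate all 1-jets. Then for general $\Phi$ the spectral curve is smooth, and it is separable over $C$.*

PROOF. Fix $p\in C$ and write the 1-jet of the characteristic polynomial at $p$ as $\chi_0(y)+\varepsilon\chi_1(y)$. There is a singular point over $p$ exactly when $\chi_0,\chi_0',\chi_1$ have a common root. A given root imposes three independent linear conditions, so these jets have codimension at least 2.

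The matrices without a cyclic vector have codimension 3. Any other matrix is conjugate to a companion matrix, so the characteristic polynomial map is smooth at it. Hence the maps $\Phi$ giving a singularity over $p$ have codimension at least 2. As $p$ varies they sweep out a set of codimension at least 1.

Separability holds as soon as $\Phi$ has distinct eigenvalues at one point. ∎

From now on $k$ is a prime number.

**Definition 3.** A *system of order* $r\ge0$ is a family $\boldsymbol\rho=(\rho_\alpha)$ of types, indexed by $\alpha\in\{0,1,\dots,k\}^r$. We require that all $\rho_\alpha(1)$ equal the same number $m$, and that the numbers $\delta_\alpha=\rho_0'(1)-\rho_\alpha'(1)$ have the form
$$\delta_\alpha=\sum_{s=1}^r\delta(s,\alpha_s),\qquad\delta(s,0)=0.\tag{2}$$
The stack $\mathcal H(\boldsymbol\rho)$ classifies coverings $C$ together with line bundles $L_{s,j}$, $1\le s\le r$, $1\le j\le k$, such that every product
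$$L_\alpha=L_{1,\alpha_1}\otimes\dots\otimes L_{r,\alpha_r}\qquad(L_{s,0}=\mathcal O_C)$$
has type $\rho_\alpha$.

A system of order zero is a single type, and its stack is a Maroni stratum. We now show how to lower the order by one.

Let $r\ge1$ and suppose that all $\rho_\alpha$ have degree at most $c$. Put
$$u=4kc,\qquad c_1=ku,\qquad w_j=4c_1+4jc\quad(1\le j\le k).$$
Writing $\alpha=(\beta,j)$, where $j$ is the last index, we define
$$\tilde\rho_\beta=\rho_{\beta,0}\sum_{i=0}^{k-1}t^{iu}+\sum_{j=1}^k t^{w_j}\rho_{\beta,j}.\tag{3}$$
Then
$$\tilde\rho_\beta(1)=2km,\qquad\tilde\delta_\beta=2k\,\delta_{\beta,0},\qquad\deg\tilde\rho_\beta\le20k^2c.\tag{4}$$
So $\tilde{\boldsymbol\rho}$ is a system of order $r-1$. Note that consecutive shifts in the list $0,u,\dots,(k-1)u,w_1,\dots,w_k$ differ by at least $4c$.

**Proposition 1.** *There is a good morphism $\mathcal H(\tilde{\boldsymbol\rho})\to\mathcal H(\boldsymbol\rho)$.*

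PROOF. There are four steps. In the first three we assume $r=1$, so that $\tilde\rho$ is a single type.

**Step I.** Let $\tilde C$ be a covering of type $\tilde\rho$. Applying lemma 2 with the bound $c_1$, and then with the bound $c$, we get a tower
$$\tilde C\longrightarrow C_1\longrightarrow C\longrightarrow\mathbf P^1.$$
Here $C_1$ has type $\rho_0\sum_{i<k}t^{iu}$ and $C$ has type $\rho_0$.

The quotient $M=\mathcal O_{\tilde C}/\mathcal O_{C_1}$ is a line bundle on $C_1$ of type $\sum_jt^{w_j}\rho_j$. Lemma 3, applied to its direct image on $C$, gives line bundles $L_1,\dots,L_k$ of types $\rho_1,\dots,\rho_k$. All these constructions are canonical, and they define the morphism.

The types of $\mathcal O_{C_1}$ and $M(4c_1)$ have degrees at most $c_1$. By lemma 1,
$$\deg M^{-1}\ge2g(C_1)+1.\tag{5}$$

**Step II.** We describe the tower when the base is a local ring. Let $A\subset B$ be the rings of $C$ and $C_1$. By lemma 3 and lemma 1 i), the $A$-module $B$ is free with generators of degrees $0,u,\dots,(k-1)u$. By lemma 4, $B=A[y]$ with $\deg y=u$.

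The direct image of $M$ on $C$ is isomorphic to
$$\mathcal V=\bigoplus_{j=1}^kL_j(-w_j),$$
and multiplication by $y$ is a map $\Phi:\mathcal V\to\mathcal V(u)$. Since $M$ is a faithful module, $y$ satisfies the characteristic equation of $\Phi$. Comparing ranks, we see that $C_1$ is the spectral curve of $\Phi$, and $M$ is the associated sheaf.

By (5) the sequence $0\to\mathcal O_{C_1}\to\mathcal O_{\tilde C}\to M\to0$ splits. The multiplication $M^2\to M\oplus\mathcal O_{C_1}$ then presents $\tilde C$ by an equation
$$z^2=az+b,\qquad a\in H^0(M^{-1}),\quad b\in H^0(M^{-2}).\tag{6}$$

**Step III.** Conversely, start from a point of $\mathcal H(\boldsymbol\rho)$ and form $\mathcal V$. The entries of a map $\Phi:\mathcal V\to\mathcal V(u)$ are sections of
$$L_i\otimes L_j^{-1}(u+w_j-w_i),\qquad u+w_j-w_i\ge4c.$$
By lemma 1 these maps form a vector bundle over $\mathcal H(\boldsymbol\rho)$. Let $\mathcal U_1$ be the open part where the spectral curve $C_1$ is smooth and separable over $C$. By lemmas 1 and 6 it meets every fibre.

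The curve $C_1$ has type $\rho_0\sum_{i<k}t^{iu}$. The constant term is 1, so its fibres are connected. The associated sheaf $M$ is a line bundle of type $\sum_jt^{w_j}\rho_j$, and it satisfies (5).

Therefore the pairs $(a,b)$ form a vector bundle over $\mathcal U_1$. Let $\mathcal U$ be the open part where (6) defines a smooth curve, separable over $C_1$. It meets every fibre, by lemma 6 applied to the trivial bundle of rank two and $N=M^{-1}$.

The curve (6) has type $\tilde\rho$, and step I recovers $C$ and the $L_j$ from it. We obtain morphisms
$$\mathcal U\longrightarrow\mathcal H(\tilde\rho)\longrightarrow\mathcal H(\boldsymbol\rho)$$
whose composition is good. Step II and lemma 5 complete the case $r=1$.

**Step IV.** For arbitrary $r$, consider the system $\boldsymbol\sigma=(\rho_{0,j})_j$ of order one. Formula (3) transforms it into the type $\tilde\rho_0$. It is enough to prove that
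$$\mathcal H(\tilde{\boldsymbol\rho})\cong\mathcal H(\tilde\rho_0)\times_{\mathcal H(\boldsymbol\sigma)}\mathcal H(\boldsymbol\rho).\tag{7}$$

Let $\pi:\tilde C\to C$ and $L_j$ be as in step I. For a line bundle $L$ on $C$ we have, locally on the base,
$$\pi_*\pi^*L\cong\bigoplus_{i=0}^{k-1}L(-iu)\ \oplus\ \bigoplus_{j=1}^kL\otimes L_j(-w_j).\tag{8}$$
Comparison with (3) shows that pullback of line bundles maps the right side of (7) to the left side.

Now let $\tilde L$ have type $\tilde\rho_\beta$. By lemma 3 the first term of the filtration of $\pi_*\tilde L$ is a line bundle $L$ of type $\rho_{\beta,0}$. The adjoint map $\pi^*L\to\tilde L$ is nonzero on every fibre. Both bundles have degree $2k\delta_{\beta,0}$ by (4), so it is an isomorphism. Thus the bundles $\tilde L_{s,j}$ belonging to a point of the left side descend canonically to bundles $L_{s,j}$, $s<r$.

It remains to check the types of the products. By (2), $L_\beta\otimes L_j$ has degree $\delta_{\beta,j}$. We have two decompositions of $\pi_*\pi^*L_\beta$ into line bundles, one from (8) and one from lemma 3. In both of them the degrees are the pairwise distinct numbers
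$$\delta_{\beta,0}-miu,\qquad\delta_{\beta,j}-mw_j.$$
By the Krull–Schmidt theorem, corresponding summands are isomorphic on each geometric fibre. So $L_\beta\otimes L_j$ has type $\rho_{\beta,j}$ on the fibres, for $0\le j\le k$, where $L_0=\mathcal O_C$. Up to a twist it is a direct summand of a bundle of constant type, so it has this type over the base.

Descent and pullback are mutually inverse, and (7) follows. ∎

## 3. Configurations on a plane curve

**Definition 4.** A *configuration* on $k$ points is a proper subset $\Gamma$ of the set of three-element subsets of $\{1,\dots,k\}$. Its *realization scheme* $X_\Gamma\subset(\mathbf P^2_{\mathbb Z})^k$ classifies pairwise disjoint sections $p_1,\dots,p_k$ such that $\det(p_i,p_j,p_l)$ is zero for $\{i,j,l\}\in\Gamma$ and invertible for the other triples.

The next statement is a version of Mnëv's theorem. For schemes it is due to L. Lafforgue [L], see also [LV]. We give a proof in the appendix in order to keep track of the size.

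**Lemma 7.** *Let $Y$ be an affine scheme given by finitely many polynomial equations over $\mathbb Z$. One can construct in polynomial time a configuration $\Gamma$ on a prime number of points, with a $\mathrm{PGL}_3$-invariant smooth morphism $X_\Gamma\to Y$. Its fibres are nonempty, geometrically irreducible and rational over their ground fields.*

Fix such a configuration on $k$ points. Let $d$ be the least prime with $d\ge3k+2$, and put
$$\rho_0=1+t+\dots+t^{d-1}.$$
Apply lemma 4 with $A=S$ and $u=1$. It shows that the ring of a covering of type $\rho_0$ is locally $S[y]/(F)$, where $F$ is a form of degree $d$, monic in $y$. So these coverings are the smooth plane curves of degree $d$, projected separably from the outside point $o=(0:0:1)$. The plane embedding is given by $H^0(\mathcal O_C(1))$ and is unique up to $\mathrm{PGL}_3$.

For $\alpha\in\{0,\dots,k\}^4$ consider the formal divisor
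$$D_\alpha=p_{\alpha_1}+p_{\alpha_2}+p_{\alpha_3}-p_{\alpha_4},\qquad p_0=0.$$
After cancellation write it as $D^+-D^-$, with $D^\pm$ effective. Define
$$h_\alpha=\begin{cases}0,\quad 1,\quad 1+t&\text{if }\deg D^+=0,1,2\text{ respectively},\\ 1+t+t^2&\text{if }D^+\text{ is a triple from }\Gamma,\\ 1+2t&\text{for the other }D^+\text{ of degree }3,\end{cases}$$
$$\rho_\alpha=\rho_0-(1-t)h_\alpha+(\deg D^-)(1-t)t^{d-2}.\tag{9}$$
These polynomials have nonnegative coefficients, $\rho_\alpha(1)=d$, and $\delta_\alpha=-\deg D_\alpha$. They form a system $\boldsymbol\rho^\Gamma$ of order 4.

**Lemma 8.** *Let $p_1,\dots,p_k$ be disjoint sections of a covering of type $\rho_0$ over $T$. The following conditions are equivalent:*

*i) $\mathcal O(-D_\alpha)$ has type $\rho_\alpha$ for every $\alpha$;*

*ii) the $p_j$ form a $T$-point of $X_\Gamma$, and on no fibre does a divisor $2p_i+p_j$ (possibly with $i=j$) lie on a line.*

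PROOF. We may take $T=\operatorname{Spec}\Lambda$. Recall that on a fibre the type of $L$ equals $(1-t)^2\sum_nh^0(L(n))t^n$.

For an effective divisor $D$ of degree 1, 2 or 3, let $Q_n$ be the cokernel of $H^0(\mathcal O_C(n))\to H^0(\mathcal O_D(n))$. There is an exact sequence
$$0\to Q_n\to H^1(\mathcal O(n)(-D))\to H^1(\mathcal O(n))\to0$$
whose last term is locally free. The module $Q_n$ is locally free of rank $\deg D$ for $n<0$ and of rank $\deg D-1$ for $n=0$. It vanishes for $n\ge\deg D-1$.

Only the case $n=1$, $\deg D=3$ remains. Here the evaluation map is a $3\times3$ matrix of rank at least 2 on each fibre, so locally $Q_1\cong\Lambda/(\det)$. The type (9) with $h_\alpha=1+t+t^2$ requires the determinant to be zero. The type with $h_\alpha=1+2t$ requires it to be a unit. Thus ii) is equivalent to condition i) for the effective $D_\alpha$.

We show that the other conditions in i) then follow. Let $D^-=p$ and consider
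$$0\to\mathcal O(n)(-D^+)\to\mathcal O(n)(p-D^+)\to\mathcal O(n)(p)|_p\to0.$$
For $n\ge d-2$ both line bundles have zero $H^1$.

For $n\le d-3$ the connecting map is injective on each fibre. Indeed, its composition with the projection to $H^1(\mathcal O(n))$ is dual to the evaluation of $H^0(\mathcal O(d-3-n))$ at $p$. So the cokernel of the connecting map, which is $H^1$ of the middle term, is locally free.

Hence adding $p$ increases $h^0$ by one for $n\ge d-2$ and leaves it unchanged otherwise. This gives the last term of (9). ∎

**Proposition 2.** *There is a good morphism $\mathcal H(\boldsymbol\rho^\Gamma)\to Y$.*

PROOF. Take a point of $\mathcal H(\boldsymbol\rho^\Gamma)$ and work locally on the base. The bundle $L_{4,j}$ has degree one, and its type has constant term 1. So $L_{4,j}\cong\mathcal O(p_j)$ for a uniquely determined section $p_j$.

For $s\le3$ the product $L_{s,j}\otimes L_{4,j}$ has type $\rho_0$. Hence $L_{s,j}\cong\mathcal O(-p_j)$ by lemma 1. For $i\ne j$ the type of $L_{1,i}\otimes L_{4,j}$ has no constant term, so $p_i$ and $p_j$ are disjoint.

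By lemma 8 the $p_j$ give a point of $X_\Gamma$. Its image in $Y$ is independent of the coordinates in the plane, and this defines the morphism.

Let $\mathcal U$ be the scheme of collections $(F,p_1,\dots,p_k)$, where $F$ is a monic form defining a covering, and the $p_j$ lie on the curve and satisfy condition ii) of lemma 8. By that lemma $\mathcal U$ maps to $\mathcal H(\boldsymbol\rho^\Gamma)$. We have just seen that every point over a local ring lifts to $\mathcal U$. By lemma 5 it remains to show that $\mathcal U\to Y$ is good.

Let $X^\circ\subset X_\Gamma$ be the open part where all $p_j$ differ from $o$. By invariance it meets every fibre over $Y$, so $X^\circ\to Y$ is good.

Since $d\ge3k+2$, the following data of a form of degree $d$ can be prescribed independently: its value at $o$, its 2-jets at the $p_j$, and its 1-jet at any further point. In particular, the conditions $F(o)=1$, $F(p_j)=0$ define an affine space bundle over $X^\circ$, in which $\mathcal U$ is open.

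To see that $\mathcal U$ meets a given geometric fibre, prescribe the 2-jets so that each $p_j$ is a smooth point which is not a flex, and whose tangent misses $o$ and the other $p_i$. The condition on $o$ makes the projection separable. A singularity at a given further point imposes three more conditions, so a general form with these jets defines a smooth curve. ∎

## 4. The realization problem

**Theorem 1.** *Let $Y$ be an affine scheme of finite type over $\mathbb Z$. There exist a type $\tau=1+t^{e_1}+\dots+t^{e_{m-1}}$ and a morphism*
$$\mathcal H(\tau)\longrightarrow Y$$
*with the following properties:*

*i) it is smooth and surjective, with geometrically irreducible fibres;*

*ii) it is surjective on $K$-points for every infinite field $K$;*

*iii) the numbers $m$ and $e_i$ are bounded by a polynomial in the length of the equations of $Y$, and they can be computed in polynomial time.*

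PROOF. Take $\Gamma$ from lemma 7. Apply the transformation (3) four times to $\boldsymbol\rho^\Gamma$, starting with $c=d$ and multiplying $c$ by $20k^2$ at each step. The result is a single type $\tau$. Propositions 1 and 2 give a good morphism $\mathcal H(\tau)\to Y$, which proves i) and ii).

By (4),
$$m=(2k)^4d,\qquad e_i\le(20k^2)^4d.$$
We have $d\le6k+4$ by Bertrand's postulate, and each system has at most $(k+1)^4$ members. So iii) follows from lemma 7 and the explicit formulas (3) and (9). ∎

One often considers scrollar invariants only up to a common factor, as in [VV]. This does not remove the equations.

**Theorem 2.** *Let $Y$ and $\tau$ be as above, and let $K$ be an infinite field. The following conditions are equivalent:*

*i) $Y$ has a $K$-point;*

*ii) for every $n\ge1$ there is a covering over $K$ with scrollar invariants $ne_1,\dots,ne_{m-1}$;*

*iii) such a covering exists for some $n\ge1$.*

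PROOF. Assume i). Theorem 1 gives a covering $f$ of type $\tau$ over $K$. Choose a separable map $\mathbf P^1\to\mathbf P^1$ of degree $n$ whose branch locus is disjoint from that of $f$. The pullback of $f$ is a smooth curve, separable over $\mathbf P^1$, of type $\tau(t^n)$. It is geometrically connected because this type has constant term 1. This proves ii), and ii) implies iii).

Assume iii). The transformation (3) commutes with the substitution $t\mapsto t^n$, if $c$ is replaced by $nc$. So proposition 1 gives a covering $C$ over $K$, with line bundles whose products have the types $\rho_\alpha(t^n)$, where $\rho_\alpha$ is given by (9). As in proposition 2,
$$L_{4,j}=\mathcal O(P_j),\qquad L_{s,j}=\mathcal O(-P_j)\quad(s\le3).$$
Now $P_j$ is an effective divisor of degree $n$.

The $P_j$ are pairwise disjoint. Otherwise some $\mathcal O(P_j-P_i)$ with $i\neq j$ would contain $\mathcal O(-P)$ for an effective $P$ of degree less than $n$. A nonzero binary form of degree $n-1$ vanishes on $P$. It would give a section of $\mathcal O(n-1)(P_j-P_i)$, although all exponents in the type of $\mathcal O(P_j-P_i)$ are at least $n$.

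Consider the subspaces
$$U_j=H^0(\mathcal O(n)(-P_j))\subset H^0(\mathcal O(n)).$$
By disjointness, the dimensions of their intersections are the coefficients of $t$ in the corresponding polynomials (9). For distinct indices we get
$$\dim U_i=2,\qquad\dim(U_i\cap U_j)=1,\qquad\dim(U_i\cap U_j\cap U_l)=\begin{cases}1&\text{if }\{i,j,l\}\in\Gamma,\\0&\text{otherwise.}\end{cases}$$

Thus we have $k$ distinct projective lines which meet pairwise. A triple outside $\Gamma$ forms a triangle. Any other line meets this triangle in at least two points, and so lies in its plane. In the dual plane the lines become a $K$-point of $X_\Gamma$, which maps to a $K$-point of $Y$. ∎

**Corollary 1.** *For a type $\tau$, consider the characteristics of the algebraically closed fields over which it is realized. The sets obtained in this way are exactly the finite sets of primes and their complements in the set of all characteristics.*

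PROOF. Take $Y=\operatorname{Spec}\mathbb Z/N$ or $Y=\operatorname{Spec}\mathbb Z[1/N]$. Conversely, the image of $\mathcal H(\tau)$ in $\operatorname{Spec}\mathbb Z$ is constructible by Chevalley's theorem. ∎

**Corollary 2.** *Let $K$ be an infinite field. Solvability over $K$ of polynomial systems with integer coefficients reduces in polynomial time to the realization problem over $K$, even with the invariants written in unary. In particular, the realization problem over $\mathbb C$ is NP-hard. An algorithm for it over $\mathbb Q$ would solve Hilbert's tenth problem for $\mathbb Q$.*

PROOF. The reduction is theorem 1. Boolean satisfiability is a special case of solvability of polynomial systems over any field. ∎

**Corollary 3.** *Up to smooth factors, every singularity of finite type over $\mathbb Z$ occurs on a Maroni stratum. Over $\mathbb C$ there are strata which are everywhere nonreduced, and strata with any prescribed number of connected components.*

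PROOF. The morphism of theorem 1 is smooth and surjective, with connected geometric fibres. For the last assertion take $Y=\operatorname{Spec}\mathbb Z[x]/(x^2)$, or a disjoint union of copies of $\operatorname{Spec}\mathbb Z$. ∎

**Example.** Let $\Gamma$ consist of the seven lines of the Fano plane. Then $k=7$, $d=23$ and $Y=\operatorname{Spec}\mathbb F_2$. Formulas (9) and (3) give a collection of scrollar invariants in degree
$$m=14^4\cdot23=883568.$$
It occurs in characteristic 2, and no multiple of it occurs in any other characteristic. If we delete one line from $\Gamma$, then $Y=\operatorname{Spec}\mathbb Z[1/2]$. The resulting collection has the same degree and occurs in every characteristic except 2.

**Remark.** Every covering in the strata of theorem 1 factors through intermediate curves. So the theorems concern the realization problem in its general form. They make no assertion about its variant for primitive coverings, which is also studied in [VV].

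## Appendix

Here we prove lemma 7 by von Staudt's method. Auxiliary free variables keep the points distinct, as in [L].

By introducing new variables, we can arrange that every equation says that a signed sum of monomials $1$, $x_i$, $x_ix_j$ ($i\ne j$) is zero. This takes polynomial time and does not change the scheme. We may assume that there is at least one equation, and that none of the sums is empty.

**Step I.** Introduce free variables $b_i,c_i$ and put $a_i=x_i+b_i+c_i$. We call $a_i,b_i,c_i$ the *letters*. After the substitution $x_i=a_i-b_i-c_i$, an equation becomes
$$T_1+\dots+T_s=0.$$
Up to sign, each term is 1, a letter, or a product of two letters with different indices.

For each equation introduce its own free variables $z,r_0,\dots,r_s$, and form the successive partial sums of
$$z+r_0+T_1+r_1+\dots+T_s+r_s-r_0-r_1-\dots-r_s.$$
The equation says that the last partial sum equals the first one, $z$.

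We call the following expressions *registers*: the constants 0 and 1, the letters, the products which occur, the variables $r_i$, and all partial sums except the last of each equation. They are functions on $Y\times\mathbb A^N$, where $N$ is the number of free variables.

On every fibre over $Y$, different registers are different polynomials. The letters have distinct nonzero linear parts, and the products have distinct nonzero quadratic parts. The variable $z$ occurs exactly in the partial sums of its equation. Two of these either contain different sets of the $r_i$, or differ by a single nonzero term $T_i$.

So the open subscheme $U\subset Y\times\mathbb A^N$, on which all differences of registers are invertible, maps onto $Y$. By construction, $U$ classifies assignments of values to the registers, with 0 and 1 fixed and all differences invertible, subject to a list of relations
$$\alpha+\beta=\gamma\qquad\text{or}\qquad\alpha\beta=\gamma.$$
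In each relation the three registers are different from one another and from 0. In a multiplicative relation they are also different from 1.

**Step II.** We regard the registers and $\infty$ as slopes, that is, as points of the line at infinity $\ell$. To each relation we attach four affine points $A,B,C,D$, and prescribe the slopes of their joins:

| relation | $AB$ | $AC$ | $BC$ | $AD$ | $BD$ | $CD$ |
|---|---|---|---|---|---|---|
| $\alpha+\beta=\gamma$ | $0$ | $\alpha$ | $\infty$ | $\infty$ | $\beta$ | $\gamma$ |
| $\alpha\beta=\gamma$ | $1$ | $\infty$ | $\beta$ | $\alpha$ | $0$ | $\gamma$ |

Let $G$ be the group of translations and homotheties of the affine plane. Given the first five slopes, a unique element of $G$ takes $A,B,C,D$ to
$$(0,0),\ (1,0),\ (1,\alpha),\ (0,-\beta)$$
in the first case, and to
$$(0,1),\ (-1,0),\ (0,\beta),\ (-\alpha^{-1},0)$$
in the second. The sixth slope condition is then exactly the required relation. This computation is valid over any ring. No three of the four points are collinear.

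Let $\Gamma$ consist of the triples on $\ell$, and of the triples formed by two vertices of a quadrangle and their prescribed slope. Let $q$ be the number of relations. We use $\mathrm{PGL}_3$ to normalize the points $0,1,\infty$ and the first quadrangle. This identifies $X_\Gamma$ with an open subscheme of
$$\mathrm{PGL}_3\times U\times G^{q-1}.$$

This subscheme meets every fibre over $U$. Indeed, the triples taken from $\ell$ and a single quadrangle already behave as prescribed, because the registers are distinct. Any other triple contains a point which is the only one from its quadrangle. General translations of the quadrangles make all points distinct and all such triples noncollinear.

Finally, we add points belonging to no triple of $\Gamma$ until their total number is prime. This at most doubles the number of points, and replaces $X_\Gamma$ by a fibrewise dense open subset of its product with a power of $\mathbf P^2$. The projection to $Y$ is invariant and smooth, and its fibres are nonempty open subsets of geometrically irreducible rational varieties. The number of registers and relations is polynomial in the length of the equations. ∎
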